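# Global weak solutions for two-species cross-diffusion with independent drifts and unequal mobilities in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence of weak solutions for two species that are driven by a common pressure, have different drifts and different mobilities, and have no self-diffusion. The result holds in every dimension and for all initial data of finite energy. For general data it was previously known only in dimension one. The solutions satisfy the energy-dissipation equality. We also obtain global weak solutions, for arbitrary data, of Otto's relaxed model of incompressible two-phase flow. The proof follows the energy-dissipation and chain-rule strategy of Caillet and Santambrogio, with Young's inequality replaced by a new inequality for H-measures.

## 1. Introduction

Let $\Omega$ be the torus $\mathbb T^d$ or a bounded connected Lipschitz domain in $\mathbb R^d$. Fix any $T>0$, and put $Q_t=(0,t)\times\Omega$ and $Q=Q_T$. We study

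$$\partial_t\rho_i=\operatorname{div}\big(\mu_i\rho_i(\nabla p(S)+b_i)\big)+\rho_iR_i(S),\qquad S=\rho_1+\rho_2,\quad i=1,2,\tag{1}$$

with constants $\mu_i>0$ and no-flux boundary conditions. The model goes back to Busenberg–Travis [BT] and Gurtin–Pipkin [GP], and is used for tissue growth [LLP]. When $b_i=\nabla V_i$ and $R_i=0$, it is a Wasserstein gradient flow [KM].

The a priori estimates control the gradient of $S$, but not that of either species. The flux $\rho_i\nabla p(S)$ of an approximation is therefore a product of two weakly convergent sequences.

### Previous results

* **Equal mobilities and a common drift.** The transport terms close in the equation for $S$, and existence is known in every dimension. See Gwiazda–Perthame–Świerczewska-Gwiazda [GPS], Price–Xu [PX] and Jacobs [J].
* **Different drifts, $d=1$.** Kim–Mészáros [KM] and Santambrogio–Schulz [SS] constructed segregated solutions. Mészáros–Parker [MP] and Elbar–Santambrogio [ES] treated logarithmic and fast-diffusion pressures by BV estimates. Skrzeczkowski [Sk] treated all power laws and general bounded data, with nonlocal interactions. All these results assume $\mu_1=\mu_2$.
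* **Different mobilities, $d=1$.** Segregated solutions were constructed in [BGHP]. Elbar [E] treated arbitrary bounded data for $p(s)=s$ without drifts, and explicitly left higher dimensions open.
* **Different mobilities, $d\ge2$.** Local classical solutions are due to Druet–Hopf–Jüngel [DHJ], and global measure-valued solutions to Hopf–Jüngel [HJ].

To our knowledge, for $d\ge2$ global weak solutions for general data were not known if either $b_1\ne b_2$ or $\mu_1\ne\mu_2$. We treat both cases together.

### New results

We assume the following.

* **(A1)** $p=f'$, where $f\in C([0,\infty))\cap C^2((0,\infty))$ and $f''>0$. There are $c>0$ and $m>1-1/d$ such that $f''(s)\ge cs^{m-2}$ for $s\ge1$.
* **(A2)** $b_i\in L^\infty(Q;\mathbb R^d)$ and $\operatorname{div}(b_1-b_2)\in L^1_{\rm loc}(Q)$.
* **(A3)** $R_i$ is bounded and continuous on $[0,\infty)$, and $R_i\le0$ on $[s_*,\infty)$ for some $s_*\ge1$.

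Condition (A1) includes $p=\log s$, all porous-medium laws, and the fast-diffusion laws $s^{m-1}/(m-1)$ with $m>1-1/d$.

Write $\mathcal F(S)=\int_\Omega f(S)$ and $S^{(j)}=\min\{j,\max\{1/j,S\}\}$. If every $S^{(j)}$ belongs to $L^2(0,T;H^1(\Omega))$, we define $\nabla p(S)=\nabla p(S^{(j)})$ on $\{1/j<S<j\}$. On $\{S=0\}$ we set $\nabla p(S)=0$ and $\rho_ip(S)=0$.

**Theorem 1.** *Let $d\ge1$ and assume (A1)–(A3). Let $0\le\rho_i^0\in L^1(\Omega)$, and suppose $S^0=\rho_1^0+\rho_2^0$ satisfies $\mathcal F(S^0)<\infty$. Then there exist nonnegative $\rho_1,\rho_2\in L^\infty(0,T;L^1(\Omega))$ with the following properties.*

*(a) $S$ is bounded on $(t_0,T)\times\Omega$ for each $t_0>0$, every $S^{(j)}$ lies in $L^2(0,T;H^1)$, and $\sqrt S\,\nabla p(S)\in L^2(Q)$.*

*(b) For $i=1,2$ and all $\phi\in C_c^\infty([0,T)\times\overline\Omega)$,*

$$\int_Q\Big[\rho_i\partial_t\phi-\mu_i\rho_i(\nabla p(S)+b_i)\cdot\nabla\phi+\rho_iR_i(S)\phi\Big]+\int_\Omega\rho_i^0\phi(0)=0.\tag{2}$$

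*(c) For almost every $t$,*

$$\mathcal F(S(t))+\sum_i\int_{Q_t}\Big[\mu_i\rho_i(\nabla p(S)+b_i)\cdot\nabla p(S)-\rho_iR_i(S)p(S)\Big]=\mathcal F(S^0).$$

*(d) Along a subsequence of the viscous approximations of Section 4, $\rho_i^n\rightharpoonup\rho_i$ and $S_n\to S$ in $L^1(Q)$. Moreover, $\sqrt{S_n}\,\nabla p_n(S_n)\to\sqrt S\,\nabla p(S)$ strongly in $L^2(Q_t)$ for every $t<T$.*

Vacuum is allowed, and no mixing or segregation condition is imposed. Suppose that $b_i=\nabla V_i(x)$ and $R_i=0$, and let $\mathcal E(\rho)=\mathcal F(S)+\sum_i\int V_i\rho_i$. Testing (2) with $V_i$ and adding (c) gives the energy-dissipation equality

$$\mathcal E(\rho(t))+\sum_i\mu_i\int_{Q_t}\rho_i|\nabla p(S)+\nabla V_i|^2=\mathcal E(\rho^0)\qquad\text{for a.e. }t.$$

The same method applies to the incompressible system.

**Theorem 2.** *Assume (A2). Let $\rho_i^0\ge0$ be measurable with $\rho_1^0+\rho_2^0=1$. Then there exist $\rho_i\ge0$ with $\rho_1+\rho_2=1$, and $\pi\in L^\infty(0,T;H^1(\Omega))$, such that (2) holds with $R_i=0$ and $\nabla\pi$ in place of $\nabla p(S)$. The solution is a vanishing viscosity limit along which the pressure gradients converge strongly in $L^2_{\rm loc}(Q)$.*

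This is Otto's relaxed model of two-phase Darcy flow [O]. For $\mu_i=1$ and $b_1=-b_2=e_d$, the function $\varrho=\rho_1-\rho_2$ solves the macroscopic incompressible porous media equation

$$\partial_t\varrho+\operatorname{div}(\varrho v)+\partial_{x_d}(\varrho^2)=0,\qquad v=-\nabla\pi-\varrho e_d,\qquad\operatorname{div}v=0.$$

Castro, Faraco and Gebhard [CFG] constructed local-in-time entropy solutions of this equation on $\mathbb T\times\mathbb R$ for analytic interfaces. They noted that no general existence theory was available. Theorem 2 gives global weak solutions for arbitrary data, but does not assert the entropy condition for the limit.

We do not claim uniqueness. It fails for weak solutions of (1) already on the line [CJSY, EP].

### Method

Caillet and Santambrogio [CS] solve doubly nonlinear equations without first proving compactness of gradients, and without geodesic convexity of the energy. Their argument has three steps:

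1. Pass to the limit in the energy-dissipation inequality by lower semicontinuity.
2. Prove a chain rule along the limit curve, truncating the energy density linearly near $0$ and $\infty$.
3. Identify the flux from the equality case of Young's inequality.

We follow this plan. Our chain rule is simpler than theirs, because $S$ turns out to be bounded for positive times. The main new ingredient is Proposition 3, which takes the place of Young's inequality.

Related energy comparisons appear in [PX, J, Sk]. Young measures and entropy families for (1) were used in one dimension in [Sk, E], through the div–curl lemma in the $(t,x)$-plane. Our Kruzhkov-type entropies are built on level curves of the hyperbolic variable of [DHJ]. The use of H-measures for a whole family of nonlinear functions of a sequence goes back to Panov [P].

## 2. A covariance inequality

Let $\Sigma$ be the unit sphere of $\mathbb R^{1+d}$, with points $(\tau,\xi)$. Let $\nu$ be a probability measure, with expectation $\mathbb E$.

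A *spectral covariance* is a symmetric bilinear map $M$ from $L^2(\nu)\times L^2(\nu)$ to the finite signed Borel measures on $\Sigma$, such that

$$M[X,X]\ge0,\qquad M[X,Y](\Sigma)=\operatorname{Cov}(X,Y).$$

The Cauchy–Schwarz inequality, applied on the pieces of a partition of a Borel set $E$, gives

$$|M[X,Y]|(E)\le M[X,X](E)^{1/2}\,M[Y,Y](E)^{1/2}.\tag{3}$$

Thus $M$ is continuous for the total variation norm, and vanishes if either argument is constant.

For a vector $X$ and a scalar $Y$, $M[X,Y]$ is defined componentwise. For two vectors we write $M[X;Y]=\sum_jM[X_j,Y_j]$, and similarly $\operatorname{Cov}(X;Y)$. For $k\in[0,1]$ put

$$\lambda_k=\frac{1-k}{\mu_1}+\frac k{\mu_2},\qquad b^k=(1-k)b_1+kb_2.$$

**Proposition 3.** *Let $M$ be a spectral covariance, $r$ a random variable with values in $[0,1]$, and $G\in L^2(\nu;\mathbb R^d)$. Let $b_1,b_2$ be constant vectors, and put $g_k=|r-k|$. Suppose that, for all $Y\in L^2(\nu)$ and $k\in[0,1]$,*

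$$|\xi|^2M[G,Y]=\xi\,\big(\xi\cdot M[G,Y]\big),\tag{4}$$

$$\lambda_k\tau\,M[g_k,Y]=\xi\cdot M[g_k(G+b^k),Y].\tag{5}$$

*Let $J=\mu_1r(G+b_1)+\mu_2(1-r)(G+b_2)$. Then $\operatorname{Cov}(J;G)\ge0$. If equality holds, $G$ is constant $\nu$-almost everywhere.*

*Proof.* Put

$$P=G-\mathbb EG,\qquad N_k=M[g_kP;P],\qquad I=\int_0^1\big|\mathbb E(\mathbf 1_{\{r>l\}}P)\big|^2\,dl.$$

**Step 1.** *For every finite Borel partition $(E_j)$ of $\Sigma$ and all $k_j\in[0,1]$,*

$$\sum_jN_{k_j}(E_j)\ge I.\tag{6}$$

Let $U_l=\mathbf 1_{\{r>l\}}P$ and $W_l=\mathbf 1_{\{r\le l\}}P$. As Bochner integrals in $L^2(\nu)$,

$$g_kP=\int_k^1U_l\,dl+\int_0^kW_l\,dl.$$

Set $A_l=\bigcup_{j:\,k_j<l}E_j$. The left side of (6) equals

$$\int_0^1\Big(M[U_l;P](A_l)+M[W_l;P](\Sigma\setminus A_l)\Big)\,dl.$$

Since $P=U_l+W_l$ and $M$ is symmetric, the integrand equals

$$M[U_l;U_l](A_l)+M[W_l;W_l](\Sigma\setminus A_l)+M[U_l;W_l](\Sigma).$$

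The first two terms are nonnegative. The third is $\operatorname{Cov}(U_l;W_l)=|\mathbb EU_l|^2$, because $U_l\cdot W_l=0$ and $\mathbb EW_l=-\mathbb EU_l$. This proves (6).

**Step 2.** *Let $\Sigma_0=\{\xi=0\}$. Then*

$$N_{k_*}(\Sigma_0)\ge I\qquad\text{for every }k_*\in[0,1].\tag{7}$$

The idea is to apply (6) with the level $k$ chosen according to the frequency. Define

$$\Pi=M[P;P],\qquad B_k=\xi\cdot M[P,g_k],\qquad\ell_k=\lambda_k\tau-\xi\cdot(\mathbb EG+b^k).$$

Note that $\ell_k=(1-k)\ell_0+k\ell_1$. Relation (5) reads $\xi\cdot M[g_kP,Y]=\ell_kM[g_k,Y]$. Using first (4) and then this relation, we get

$$|\xi|^2N_k=\sum_{i,j}\xi_i\xi_jM[g_kP_j,P_i]=\ell_kB_k.\tag{8}$$

Since $g_0+g_1=1$, we have $N_0+N_1=\Pi$ and $B_1=-B_0$. Hence

$$|\xi|^2\Pi=(\ell_0-\ell_1)B_0.$$

The set $Z=\{\xi\ne0,\ \ell_0=\ell_1\}$ is therefore $\Pi$-null. By (3), it is $|N_k|$-null for every $k$. On $\Sigma\setminus(\Sigma_0\cup Z)$ define $\Lambda=\ell_0/(\ell_0-\ell_1)$. There,

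$$N_0=\Lambda\Pi,\qquad N_1=(1-\Lambda)\Pi,\qquad\ell_k=(\ell_0-\ell_1)(\Lambda-k).\tag{9}$$

Fix $\delta>0$ and an integer $L\ge1$. Let $\Sigma^\delta=\{|\xi|\ge\delta\}\setminus Z$. Apply (6) to the following partition.

| Set | Level $k$ |
|---|---|
| $\Sigma_0$ | $k_*$ |
| $Z\cup\{0<\lvert\xi\rvert<\delta\}$ | $0$ |
| $\Sigma^\delta\cap\{\Lambda\le0\}$ | $0$ |
| $\Sigma^\delta\cap\{\Lambda>1\}$ | $1$ |
| $E_j=\Sigma^\delta\cap\{(j-1)/L<\Lambda\le j/L\}$, $1\le j\le L$ | $j/L$ |

By (9), the third and fourth sets give nonpositive contributions. By (3), $|B_k|(E)\le C\,\Pi(E)^{1/2}$ uniformly in $k$. Hence (8) and (9) give

$$\sum_{j=1}^L|N_{j/L}(E_j)|\le\frac C{\delta^2L}\sum_{j=1}^L\Pi(E_j)^{1/2}\le\frac{C\,\Pi(\Sigma)^{1/2}}{\delta^2\sqrt L}.$$

It follows that

$$I\le N_{k_*}(\Sigma_0)+|N_0|(\{0<|\xi|<\delta\})+C\delta^{-2}L^{-1/2}.$$

Letting $L\to\infty$ and then $\delta\to0$ proves (7).

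**Step 3.** Multiply (5) for $k=0$ by $\mu_1$, multiply it for $k=1$ by $\mu_2$, and add. This gives $\xi\cdot M[J,Y]=0$ for all $Y$. Together with (4), we obtain $|\xi|^2M[J;G]=0$. So $M[J;G]$ is concentrated on $\Sigma_0$.

On $\Sigma_0$ we have $\tau=\pm1$, and (5) with $k=0$ gives $M[r,Y]=0$ there. The vector $J-(\mu_1g_0+\mu_2g_1)P$ is an affine function of $r$. Therefore, by (7),

$$\operatorname{Cov}(J;G)=\mu_1N_0(\Sigma_0)+\mu_2N_1(\Sigma_0)\ge(\mu_1+\mu_2)I\ge0.$$

If the covariance vanishes, then $I=0$, and so $\mathbb E(rP)=\int_0^1\mathbb EU_l\,dl=0$. Thus $P$ is orthogonal to all affine functions of $r$, and

$$0=\mathbb E(J\cdot P)=\mathbb E\big[(\mu_1r+\mu_2(1-r))|P|^2\big].$$

Hence $P=0$. ∎

## 3. The defect in the dissipation

We use two classical results. Here $O\subset\mathbb R^{1+d}$ is open, with points $z=(t,x)$.

**H-measures** (Tartar [T], Gérard [G]). Consider countably many real sequences $u_n^\alpha\rightharpoonup0$ in $L^2(O)$. Along a subsequence there are Radon measures $\mathsf m^{\alpha\beta}$ on $O\times\Sigma$ such that

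$$\int\varphi^2\psi\,d\mathsf m^{\alpha\beta}=\lim_n\operatorname{Re}\int_{\mathbb R^{1+d}}\psi(\zeta/|\zeta|)\,\widehat{\varphi u_n^\alpha}\;\overline{\widehat{\varphi u_n^\beta}}\,d\zeta\tag{10}$$

for all real $\varphi\in C_c(O)$ and $\psi\in C(\Sigma)$. The *localization principle* states that if $\partial_tu_n^0-\sum_j\partial_{x_j}u_n^j\to0$ in $H^{-1}_{\rm loc}$, then $\tau\mathsf m^{0\beta}=\sum_j\xi_j\mathsf m^{j\beta}$ for every $\beta$.

**Murat's lemma** (see [Ev, Ch. 1]). Suppose a sequence is bounded in $W^{-1,q}_{\rm loc}$ for some $q>2$. If it is the sum of a sequence precompact in $H^{-1}_{\rm loc}$ and a locally bounded sequence of measures, then it is precompact in $H^{-1}_{\rm loc}$.

**Proposition 4.** *Assume (A2). Let $O\Subset Q$ be an open cylinder and let $\varepsilon_n\downarrow0$. Suppose that $\rho_i^n\ge0$, $\nabla\rho_i^n\in L^2(O)$, and*

$$\partial_t\rho_i^n=\operatorname{div}F_i^n+\varepsilon_n\Delta\rho_i^n+\sigma_i^n,\qquad F_i^n=\mu_i\rho_i^n(G_n+b_i),\qquad|\sigma_i^n|\le C\rho_i^n.\tag{11}$$

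*Put $S_n=\rho_1^n+\rho_2^n$ and $F_n=F_1^n+F_2^n$. Assume that:*

* *$C^{-1}\le S_n\le C$, $S_n\to S$ almost everywhere, and $\nabla S_n$ is bounded in $L^2(O)$;*
* *$G_n$ is curl-free in $x$ and bounded in $L^q(O)$ for some $q>2$;*
* *$G_n\rightharpoonup G$, $F_n\rightharpoonup F$ and $G_n\cdot F_n\rightharpoonup G\cdot F+\mathfrak d$ in $L^1(O)$.*

*Then $\mathfrak d\ge0$ almost everywhere. If $\mathfrak d=0$ almost everywhere, then $G_n\to G$ in $L^2(O)$.*

*Proof.* We omit the index $n$ in Steps 1 and 2. There we apply the chain rule to smooth functions of a bounded $u$ with $\nabla u\in L^2$ and $\partial_tu\in\operatorname{div}L^2+L^1$. This is justified by mollification in space and time.

**Step 1: the viscous terms.** Test (11) with $\mu_i^{-1}\varphi\log(\rho_i+\eta)$, where $0\le\varphi\in C_c^\infty(O)$ and $0<\eta<1$, and sum over $i$. Integrate the viscous term containing $\nabla\varphi$ by parts once more. Since $\rho_i|\log(\rho_i+\eta)|\le C$, we obtain

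$$\sum_i\int\varphi\left[\frac\varepsilon{\mu_i}\frac{|\nabla\rho_i|^2}{\rho_i+\eta}+\frac{\rho_i}{\rho_i+\eta}\nabla\rho_i\cdot(G+b_i)\right]\le C_\varphi.$$

As $\eta\to0$, the contribution of the second terms tends to

$$\int\varphi\,\nabla S\cdot(G+b_2)-\int\rho_1\operatorname{div}\big(\varphi(b_1-b_2)\big),$$

which is bounded uniformly in $n$. Hence

$$\sqrt\varepsilon\,\nabla\rho_i\ \text{ is bounded in }L^2_{\rm loc}(O).\tag{12}$$

**Step 2: entropies.** For $\kappa>0$ and $s>0$, let $K(s)\in(0,s)$ be the unique solution of

$$K=\kappa(s-K)^{\mu_1/\mu_2},$$

and put $k_\kappa(s)=K(s)/s$. The function $K$ is smooth. For fixed $s$, the map $\kappa\mapsto k_\kappa(s)$ is a homeomorphism of $(0,\infty)$ onto $(0,1)$. Writing $k=k_\kappa(s)$, logarithmic differentiation gives

$$\mu_1(1-K')=\frac{1-k}{\lambda_k},\qquad\mu_2K'=\frac k{\lambda_k}.$$

Now evaluate $K$ and $k$ at $S$, and set

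$$h=\rho_1-K(S),\qquad V=\frac{G+b^k}{\lambda_k},\qquad\gamma(S)=\frac{Sk(1-k)}{\lambda_k}.$$

Since $\rho_1=kS+h$ and $\rho_2=(1-k)S-h$,

$$(1-K')F_1-K'F_2=hV+\gamma(S)(b_1-b_2).$$

Consequently $\partial_th=\operatorname{div}(hV)+\varepsilon\Delta h+e$, where

$$e=\operatorname{div}\big(\gamma(S)(b_1-b_2)\big)+K''\nabla S\cdot(F_1+F_2+\varepsilon\nabla S)+(1-K')\sigma_1-K'\sigma_2.$$

By the hypotheses, $e$ is bounded in $L^1(O)$ uniformly in $n$.

For $\beta(h)=(h^2+\eta^2)^{1/2}$, convexity gives

$$\partial_t\beta(h)-\operatorname{div}\big(\beta'(h)hV\big)-\varepsilon\Delta\beta(h)\le|e|-h\beta''(h)\,\nabla h\cdot V.$$

The factor $h\beta''(h)$ is bounded by $1$ and tends to zero pointwise as $\eta\to0$. For fixed $n$ we therefore get

$$\partial_t|h|-\operatorname{div}(|h|V)-\varepsilon\Delta|h|\le|e|.$$

The difference of the two sides is a nonnegative measure. Its action on each fixed test function is bounded uniformly in $n$. So the left side is a locally bounded sequence of measures.

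By (12), $\varepsilon\Delta|h|\to0$ in $H^{-1}_{\rm loc}$. Also $|h|$ and $|h|V$ are bounded in $L^q$. Murat's lemma gives

$$\partial_t|h_n|-\operatorname{div}(|h_n|V_n)\ \text{ is precompact in }H^{-1}_{\rm loc}(O).\tag{13}$$

**Step 3: a spectral covariance at almost every point.** Put $r_n=\rho_1^n/S_n$. The functions $\mathbf u_n=(S_n,r_n,G_n,b_1,b_2)$ take values in a fixed closed set $\mathcal X$ on which only the coordinate $G$ is unbounded and the coordinate $S$ is bounded away from zero. Along a subsequence they generate a Young measure $(\nu_z)$. For almost every $z$, the coordinates $S,b_1,b_2$ are constant $\nu_z$-almost everywhere.

Choose a countable $\mathbb Q$-vector space $\mathcal D\subset C_c(\mathcal X)$ that is dense in $C_0(\mathcal X)$. For $X,Y\in\mathcal D$, let $\mathsf m[X,Y]$ be the measure (10) of the sequences

$$X(\mathbf u_n)-\langle\nu_z,X\rangle,\qquad Y(\mathbf u_n)-\langle\nu_z,Y\rangle.$$

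It is symmetric and $\mathbb Q$-bilinear in $(X,Y)$, and $\mathsf m[X,X]\ge0$. By Plancherel's theorem, its projection to $O$ is $\operatorname{Cov}_{\nu_z}(X,Y)\,dz$. Disintegrating the measures $\mathsf m[X,X]$ and polarizing, we can write

$$\mathsf m[X,Y]=M_z[X,Y]\,dz.\tag{14}$$

Disintegration is unique and $\mathcal D$ is countable. So, outside one null set of points $z$, the map $M_z$ is symmetric, $\mathbb Q$-bilinear and nonnegative on the diagonal, and its total mass is the covariance. In particular (3) holds. Thus $M_z$ extends by continuity to a spectral covariance on $L^2(\nu_z)$.

Formula (14) remains true for continuous $X,Y$ of at most linear growth. Indeed, the $L^q$ bound provides $X^j\in\mathcal D$ with

$$\sup_n\|X(\mathbf u_n)-X^j(\mathbf u_n)\|_{L^2(O)}\to0.$$

Then also $\int_O\|X-X^j\|_{L^2(\nu_z)}^2\,dz\to0$. Approximate $Y$ in the same way. The right side of (10) converges by Plancherel's theorem, uniformly in $n$, and the right side of (14) converges by (3).

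**Step 4: conclusion.** Apply the localization principle to $\operatorname{curl}G_n=0$, and to (13) for all rational $\kappa>0$. Recall that $|h_n|=S_n|r_n-k_\kappa(S_n)|$. For almost every $z$ and all $Y\in\mathcal D$, we obtain (4), and we obtain (5) for $k=k_\kappa(S(z))$. These levels are dense in $[0,1]$. By continuity of $M_z$, (4) and (5) hold for all $k\in[0,1]$ and all $Y\in L^2(\nu_z)$.

Since $q>2$, the Young measure represents the weak limit of $G_n\cdot F_n$. Hence

$$\mathfrak d(z)=S(z)\operatorname{Cov}_{\nu_z}(J;G),$$

which is nonnegative by Proposition 3. If $\mathfrak d=0$, the $G$-marginal of $\nu_z$ is a Dirac mass for almost every $z$. Then $G_n\to G$ in measure, and hence in $L^2(O)$, along the subsequence. The argument applies to every subsequence, so the whole sequence converges. ∎

## 4. The viscous approximation

Subtracting an affine function from $f$ does not change (1). It changes (c) only by a multiple of the mass balance. We may therefore assume $f(1)=p(1)=0$, so that $f\ge0$. We may also assume $m\le1$ in (A1).

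Convexity and continuity of $f$ at $0$ give $sp(s)\to0$ as $s\to0$, and $\int_0^1sf''(s)\,ds<\infty$.

### 4.1 Construction

Let $\varepsilon_n=1/n$, and define

$$f_n''(s)=\min\Big\{f''(s),\frac n{1+s}\Big\},\quad f_n(1)=f_n'(1)=0,\quad p_n=f_n',\quad L_n(s)=\int_0^suf_n''(u)\,du.$$

Then $p_n$ is Lipschitz and $|p_n|\le|p|$. Also $0\le f_n\uparrow f$, locally uniformly on $[0,\infty)$. On any compact subset of $(0,\infty)$, $f_n=f$ for large $n$.

We solve (11) on $Q$, with zero total flux on $\partial\Omega$ and with

$$G_n=\nabla p_n(S_n),\qquad\sigma_i^n=\rho_i^nR_i(S_n),\qquad\rho_i^n(0)=\rho_i^0\min\{1,n/S^0\}.$$

Solutions are sought in $\mathcal W=L^2(0,T;H^1)\cap H^1(0,T;(H^1)^*)$.

The functions $A_i(u)=u_i^+f_n''(u_1^++u_2^+)$, set to zero when $u_i\le0$, are bounded and continuous on $\mathbb R^2$. Given $u\in L^2(Q)^2$, consider the linear system

$$\partial_t\rho_i=\varepsilon_n\Delta\rho_i+\mu_i\operatorname{div}\big(A_i(u)\nabla(\rho_1+\rho_2)+\rho_ib_i\big)+\rho_iR_i(u_1^++u_2^+).$$

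In the unknowns $(\rho_1,N(\rho_1+\rho_2))$ its principal part is triangular, and it is coercive if $N\ge\mu_1n/\varepsilon_n$. Lions' theorem gives a unique solution, bounded in $\mathcal W^2$ independently of $u$.

The solution map is compact on $L^2(Q)^2$ by the Aubin–Lions lemma. It is continuous by dominated convergence of the coefficients and uniqueness. Schauder's theorem gives a fixed point. At the fixed point $A_i=0$ on $\{\rho_i<0\}$, so testing with the negative part of $\rho_i$ and using Gronwall's lemma gives $\rho_i\ge0$. This is the required solution.

With $\sigma_n=\sigma_1^n+\sigma_2^n$, the total density satisfies

$$\partial_tS_n=\operatorname{div}\big(a_n\nabla L_n(S_n)+\varepsilon_n\nabla S_n+S_n\bar b_n\big)+\sigma_n.\tag{15}$$

Here $\min\mu_i\le a_n(t,x)\le\max\mu_i$, $|\bar b_n|\le C$ and $|\sigma_n|\le CS_n$. Moreover $\sigma_n\le0$ where $S_n\ge s_*$.

For fixed $n$, (15) can be read as a linear uniformly parabolic equation with bounded coefficients and bounded initial datum. So $S_n\in L^\infty(Q)$ by the classical maximum estimate [LSU, Ch. II–III]. All constants below are independent of $n$.

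### 4.2 Energy estimates

Integrating (15) gives $\sup_t\int_\Omega S_n\le C$. Put

$$\psi(s)=C_0\big(s+\hat s|p(\hat s)|\big),\qquad\hat s=\min\{s,s_*\}.$$

This function is continuous, has linear growth and vanishes at $0$. For $C_0$ large, Young's inequality and (A3) give

$$D_n:=G_n\cdot F_n-p_n(S_n)\sigma_n+\psi(S_n)\ge cS_n|G_n|^2+|p_n(S_n)\sigma_n|.\tag{16}$$

Test (15) with $p_n(S_n)$ and drop the nonnegative viscous dissipation. Since $f_n(S_n(0))\le f(S^0)$, we get the energy-dissipation inequality

$$\int_\Omega f_n(S_n(t))+\int_{Q_t}D_n\le\mathcal F(S^0)+\int_{Q_t}\psi(S_n)\le C.\tag{17}$$

Next, test (11) with $\varepsilon_n\log(1+\rho_i^n)$. Young's inequality, (16) and (17) give

$$\varepsilon_n^2\int_Q\frac{|\nabla\rho_i^n|^2}{1+\rho_i^n}\le C\varepsilon_n\log(1+n)+\int_Q\frac{|F_i^n|^2}{1+\rho_i^n}\le C.\tag{18}$$

### 4.3 An upper bound and compactness of the total density

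**Lemma 5.** *Let $\beta=(m-1+2/d)^{-1}$. Then $S_n\le Ct^{-\beta}$ on $Q$.*

*Proof.* We omit the index $n$ from $S_n$. Put $\omega(t)=(T/t)^\beta\ge1$. Since $1-m<1/d<1/\beta$, we have $\omega^{1-m}\le T/t$.

Let $2H=\operatorname{ess\,sup}_QS/\omega$, which is finite. We may assume that $H\ge s_*$ and $H\ge2|\Omega|^{-1}\sup_t\int S$. For $H\le k\le2H$ put

$$v=(S-k\omega)_+,\qquad\Theta(k)=\operatorname*{ess\,sup}_t\ \omega(t)\,\big|\{S(t)>k\omega(t)\}\big|\le C/H.$$

Where $v>0$ we have $H\omega\le S\le2H\omega$ and $v\le H\omega$. There we also have $L_n'(S)\ge c(H\omega)^{m-1}$ and $\sigma_n\le0$. Testing (15) with $v$ gives

$$\frac d{dt}\int v^2+c(H\omega)^{m-1}\int|\nabla v|^2\le C\Big((H\omega)^{3-m}+\frac{(H\omega)^2}t\Big)|\{v>0\}|\le\frac{CH^{3-m}\omega\,\Theta(k)}t.$$

Since $|\{v(t)>0\}|\le|\Omega|/2$, the $L^1$ Sobolev–Poincaré inequality applied to $v^2$ yields

$$\int v^2\le C|\{v>0\}|^{2/d}\int|\nabla v|^2.$$

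Suppose $\Theta(k)>0$ and let $y=\omega^{-1}\int v^2$. Using $y\le H^2\Theta(k)$ and $\omega^{m-1+2/d}=T/t$, we find

$$ty'+cH^{m-1}\Theta(k)^{-2/d}\,y\le CH^{3-m}\Theta(k).$$

Since $S$ is bounded, $y=0$ for small $t$. Hence $y\le CH^{4-2m}\Theta(k)^{1+2/d}$, and therefore

$$(l-k)^2\Theta(l)\le CH^{4-2m}\Theta(k)^{1+2/d}\qquad(l>k\ge H).$$

This also holds when $\Theta(k)=0$, in particular for $k>2H$.

Stampacchia's iteration lemma [St, Lemme 4.1] now gives $\Theta(H+\delta)=0$ for $\delta=CH^{2-m}\Theta(H)^{1/d}$. Thus $2H\le H+CH^{2-m-1/d}$. Since $2-m-1/d<1$, we conclude that $H\le C$. ∎

Lemma 5 and the mass bound show that $(S_n)$ is equi-integrable on $Q$.

Let $\chi'\in C_c^\infty((0,\infty))$. By (16) and (17), $\chi(S_n)$ is bounded in $L^2(0,T;H^1)$. Moreover,

$$\partial_t\chi(S_n)=\operatorname{div}\big(\chi'(S_n)(F_n+\varepsilon_n\nabla S_n)\big)-\chi''(S_n)\nabla S_n\cdot(F_n+\varepsilon_n\nabla S_n)+\chi'(S_n)\sigma_n$$

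is bounded in $L^2(0,T;(H^1)^*)+L^1(Q)$. The Aubin–Lions–Simon lemma [Si] makes $\chi(S_n)$ precompact in $L^2(Q)$. Approximating the identity by such functions $\chi$ and using equi-integrability, we obtain a subsequence with

$$S_n\to S\ \text{ in }L^1(Q)\text{ and a.e.},\qquad\rho_i^n\rightharpoonup\rho_i\ \text{ in }L^1(Q).\tag{19}$$

The same estimates give $S^{(j)}\in L^2(0,T;H^1)$ for every $j$.

### 4.4 A local lower bound

**Lemma 6.** *Almost every point of $\{S>0\}$ lies in an open cylinder $O\Subset Q$ with the following property. For large $n$, $C_O^{-1}\le S_n\le C_O$ on $O$, and $\nabla S_n$ and $G_n$ are bounded in $L^q(O)$ for some $q>2$.*

*Proof.* We use De Giorgi's iteration. Let $(t_0,x_0)$ be a Lebesgue point of $S$ for the cylinders

$$Z_\delta=(t_0-\delta^2,t_0+\delta^2)\times B_\delta(x_0),$$

with value $3a>0$. Constants in this proof may depend on $a$.

For $k\in[a,2a]$ put

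$$w(s)=(L_n(k)-L_n(s))_+,\qquad\Psi(s)=\int_s^\infty w.$$

For large $n$, $L_n'$ is bounded above and below on $[a/2,2a]$, and $L_n(2a)\le C$. Hence, for $s\ge0$, $w(s)$ is comparable to $(k-s)_+$ and $\Psi(s)$ is comparable to $(k-s)_+^2$.

Write $w=w(S_n)$. Test (15) with $-w\eta^2$, where $\eta\in C_c^\infty(Q;[0,1])$. The viscous term satisfies

$$\varepsilon_n\int\nabla S_n\cdot\nabla(w\eta^2)\le\varepsilon_n\int\Psi(S_n)\Delta(\eta^2).$$

On $\{S_n<k\}$ we have $\nabla L_n(S_n)=-\nabla w$, and $w$, $S_n\bar b_n$ and $\sigma_n$ are bounded. Young's inequality gives

$$\sup_t\int(w\eta)^2+\int_Q|\nabla(w\eta)|^2\le C\big\|1+|\partial_t\eta|+|\nabla\eta|^2+|\Delta\eta|\big\|_\infty\,\big|\{S_n<k\}\cap\operatorname{supp}\eta\big|.\tag{20}$$

Take $\delta\le1$ with $Z_\delta\Subset Q$, and set

$$k_j=a(1+2^{-j}),\qquad\delta_j=\tfrac\delta2(1+2^{-j}),\qquad Y_j=\delta^{-d-2}\big|\{S_n<k_j\}\cap Z_{\delta_j}\big|.$$

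Use (20) with $k=k_j$ and a cutoff between $Z_{\delta_{j+1}}$ and $Z_{\delta_j}$. Its right side is at most $C4^j\delta^dY_j$. On $\{S_n<k_{j+1}\}\cap Z_{\delta_{j+1}}$ we have $w\eta\ge c2^{-j}$. The parabolic Sobolev inequality

$$\iint|u|^{2+4/d}\le C\Big(\sup_t\int u^2\Big)^{2/d}\iint|\nabla u|^2,$$

applied to $u=w\eta$, gives $Y_{j+1}\le C^{j+1}Y_j^{1+2/d}$. Thus $Y_j\to0$ whenever $Y_0$ is below a positive threshold independent of $n$ and $\delta$.

By (19),

$$\limsup_nY_0\le\delta^{-d-2}|\{S\le2a\}\cap Z_\delta|,$$

and the right side tends to zero with $\delta$. Fix $\delta$ small. Then $S_n\ge a$ on $Z_{\delta/2}$ for all large $n$. Lemma 5 gives the upper bound.

On this cylinder, (15) has the form $\partial_tS_n=\operatorname{div}(\mathcal A\nabla S_n+g)+g_0$. Here $C^{-1}\le\mathcal A\le C$, and $S_n,g,g_0$ are uniformly bounded. For such equations the parabolic Meyers estimate [GS, ABES] bounds the gradient in $L^q$ on smaller cylinders, for some $q>2$. Take $O=Z_{\delta/4}$, and note that $G_n=f''(S_n)\nabla S_n$ there for large $n$. ∎

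## 5. Proof of Theorem 1

### 5.1 The limit continuity equations

Let $\mathcal P$ be the union of the cylinders given by Lemma 6. Countably many of them cover $\mathcal P$, and $\mathcal P=\{S>0\}$ up to a null set. Put $G=\nabla p(S)$ and $\sigma=\sum_i\rho_iR_i(S)$.

On each of these cylinders, $G_n\rightharpoonup G$ and $p_n(S_n)\sigma_n\rightharpoonup p(S)\sigma$. By (16), (17) and weak lower semicontinuity,

$$S|G|^2+|p(S)\sigma|\in L^1(Q).\tag{21}$$

Together with Section 4.3, this proves (a).

We have $|F_i^n|\le\sqrt{S_n}\,W_n$, where $W_n=C\sqrt{S_n}(1+|G_n|)$ is bounded in $L^2(Q)$. So $F_i^n$ is equi-integrable. Along a subsequence,

$$F_i^n\rightharpoonup F_i\ \text{ in }L^1(Q),\qquad|F_i|\le\sqrt S\,W\ \text{ for some }W\in L^2(Q).\tag{22}$$

By (18), $\varepsilon_n\nabla\rho_i^n$ is also equi-integrable. It tends to zero in distributions, hence weakly in $L^1(Q)$. Therefore

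$$\partial_t\rho_i=\operatorname{div}F_i+\rho_iR_i(S),\qquad\rho_i(0)=\rho_i^0,\tag{23}$$

against the test functions of (2). It remains to identify $F_i$.

Put $F=F_1+F_2$. After a diagonal extraction,

$$G_n\cdot F_n\rightharpoonup G\cdot F+\mathfrak d\quad\text{in }L^1_{\rm loc}(\mathcal P).$$

Proposition 4 gives $\mathfrak d\ge0$.

### 5.2 The chain rule

**Lemma 7.** *There is a constant $e_0\ge\mathcal F(S^0)$ such that, for almost every $t$,*

$$\mathcal F(S(t))+\int_{Q_t}\big(G\cdot F-p(S)\sigma\big)=e_0.$$

*Proof.* As in [CS], let $f^j$ equal $f$ on $[1/j,j]$, and extend it by its tangent lines. Then $f^j\uparrow f$, and $(f^j)'(S)=p(S^{(j)})\in L^2(0,T;H^1)$.

By (22), (23) and Lemma 5, $\partial_tS\in L^2_{\rm loc}(0,T;(H^1)^*)$. We use the convexity argument of [AL]. The function $E_j(t)=\int_\Omega f^j(S(t))$ satisfies

$$E_j(t+h)-E_j(t)\ge\int_\Omega\big(S(t+h)-S(t)\big)\,p(S^{(j)}(t)).$$

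Divide by $h$, and let $h\to0$ from each side. In distributions on $(0,T)$ we obtain

$$E_j'=-\int_\Omega\mathbf 1_{\{1/j<S<j\}}\,G\cdot F+\int_\Omega p(S^{(j)})\,\sigma.$$

By (21) and (22), $G\cdot F$ and $p(S)\sigma$ are integrable on $Q$. Also $|p(S^{(j)})\sigma|\le|p(S)\sigma|$. Monotone and dominated convergence as $j\to\infty$ give the stated identity, with

$$e_0=\operatorname*{ess\,lim}_{t\downarrow0}\mathcal F(S(t)).$$

By (23), $S(t)\to S^0$ in distributions as $t\downarrow0$. Lower semicontinuity of nonnegative convex integral functionals gives $e_0\ge\mathcal F(S^0)$. ∎

### 5.3 Identification of the flux

Let $D=G\cdot F-p(S)\sigma+\psi(S)$. This function is integrable and vanishes almost everywhere outside $\mathcal P$. We have $D_n\ge0$ and $D_n\rightharpoonup D+\mathfrak d$ in $L^1_{\rm loc}(\mathcal P)$.

Exhaust $\mathcal P$ by compact sets, and use (17), (19) and Fatou's lemma. For almost every $t$,

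$$\mathcal F(S(t))+\int_{Q_t\cap\mathcal P}(D+\mathfrak d)\le\mathcal F(S(t))+\limsup_n\int_{Q_t}D_n\le\mathcal F(S^0)+\int_{Q_t}\psi(S).\tag{24}$$

By Lemma 7, this implies

$$e_0+\int_{Q_t\cap\mathcal P}\mathfrak d\le\mathcal F(S^0).$$

Since $e_0\ge\mathcal F(S^0)$ and $\mathfrak d\ge0$, we conclude that $e_0=\mathcal F(S^0)$ and $\mathfrak d=0$.

The equality case of Proposition 4 now gives $G_n\to G$ in $L^2_{\rm loc}(\mathcal P)$. Hence

$$F_i=\mu_i\rho_i(G+b_i)\quad\text{on }\mathcal P.$$

Outside $\mathcal P$ both sides vanish, by (22). Thus (23) is (b), and Lemma 7 is (c).

Finally, equality holds throughout (24). For compact $\mathcal K\subset Q_t\cap\mathcal P$, (16) therefore gives

$$c\limsup_n\int_{Q_t\setminus\mathcal K}S_n|G_n|^2\le\limsup_n\int_{Q_t\setminus\mathcal K}D_n=\int_{Q_t\setminus\mathcal K}D.$$

The right side tends to zero as $\mathcal K$ exhausts $Q_t\cap\mathcal P$. Together with strong convergence on $\mathcal K$ and (19), this proves (d). ∎

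## 6. Proof of Theorem 2

Let $\varepsilon_n=1/n$. Given $u\in L^2(Q)$, let $\hat u$ be its truncation to $[0,1]$, and put

$$F_1=\mu_1\hat u(\nabla\pi+b_1),\qquad F_2=\mu_2(1-\hat u)(\nabla\pi+b_2).$$

Here $\pi(t)\in H^1(\Omega)$ is the unique mean-zero solution of the uniformly elliptic problem

$$\int_\Omega(F_1+F_2)\cdot\nabla\phi=0\qquad\text{for all }\phi\in H^1(\Omega).\tag{25}$$

It satisfies $\|\pi(t)\|_{H^1}\le C$. Let $r\in\mathcal W$ solve

$$\partial_tr=\operatorname{div}(F_1+\varepsilon_n\nabla r),\qquad r(0)=\rho_1^0,$$

with zero total flux. As in Section 4.1, the map $u\mapsto r$ is continuous on $L^2(Q)$ and has precompact range. So it has a fixed point $r_n$.

By (25), $1-r_n$ solves the same equation with $F_2$ in place of $F_1$. Now $F_1=0$ on $\{r_n<0\}$ and $F_2=0$ on $\{r_n>1\}$. Testing with negative parts gives $0\le r_n\le1$.

Thus $(\rho_1^n,\rho_2^n)=(r_n,1-r_n)$ satisfies (11) with $S_n=1$, $\sigma_i^n=0$ and $G_n=\nabla\pi_n$. Meyers' interior estimate [M], applied to (25) at each time, bounds $G_n$ in $L^q_{\rm loc}(Q)$ for some $q>2$. Testing with $\varepsilon_nr_n$ bounds $\varepsilon_n\nabla r_n$ in $L^2(Q)$, so this term tends weakly to zero.

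Pass to a subsequence such that $\rho_i^n\rightharpoonup\rho_i$ and $F_i^n\rightharpoonup F_i$ in $L^2(Q)$, and $\pi_n\rightharpoonup\pi$ weakly-* in $L^\infty(0,T;H^1)$. With $F=F_1+F_2$, we may also assume

$$G_n\cdot F_n\rightharpoonup\nabla\pi\cdot F+\mathfrak d\quad\text{in }L^1_{\rm loc}(Q).$$

Proposition 4 gives $\mathfrak d\ge0$. By (25) and its weak limit,

$$\int_QG_n\cdot F_n=0=\int_Q\nabla\pi\cdot F.$$

Since $G_n\cdot F_n\ge-C$, exhausting $Q$ by compact sets gives $\int_Q\mathfrak d\le0$. Hence $\mathfrak d=0$, and Proposition 4 gives $\nabla\pi_n\to\nabla\pi$ in $L^2_{\rm loc}(Q)$. Therefore $F_i=\mu_i\rho_i(\nabla\pi+b_i)$, and passing to the limit in the weak form of (11) proves the theorem. ∎
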